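\documentclass[11pt]{article}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{fullpage}
\usepackage{framed}
\usepackage[labelfont=bf]{caption}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{rem}{Remark}[section]
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand\card[1]{\left| #1 \right|}
\newcommand\ceil[1]{\lceil{#1}\rceil}
\newcommand\floor[1]{\lfloor{#1}\rfloor}
\newcommand\bits{\{0,1\}}

\begin{document}

\title{Deterministic Routing on the Hypercube Without Slowdown}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic on-line algorithm that routes any permutation on the $N$-node hypercube in $O(\log N)$ steps. This is optimal, and it matches the 1981 randomized algorithm of Valiant and Brebner. The best earlier deterministic bound we know of is $O(\log N\log\log N)$, from the 1990 work of Cypher and Plaxton. As in the model of Valiant and Brebner, every edge can carry a packet in every step. We count only communication steps, and the nodes use tables that depend on $N$ but not on the permutation.

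The algorithm rests on two techniques:
\begin{enumerate}
\item \textbf{Sketching the congestion:} Following Grossman and Moshkovitz, we fix the random choices by a union bound over sketches instead of inputs. Our sketch lists the places where packets are lost. For one fixed choice of the randomness, the number of packets that fail is always bounded in terms of the length of this list.

\item \textbf{Rerouting stragglers:} Packets that fail are detected after a short part of their route, and are passed to a second algorithm that exploits their small number. A recursive version of this step has total overhead $O(\log N)$.
\end{enumerate}
\end{abstract}

\section{Introduction}

\subsection{Routing on the Hypercube}

Every node of an $N$-node hypercube holds a packet. The packets have distinct destinations, and each node knows only the destination of its own packet. How many steps does it take to deliver them all? The diameter gives a lower bound of $\log N$. Valiant and Brebner~\cite{VB,Valiant} showed that $O(\log N)$ steps suffice with high probability if every packet first travels to a random node. Their algorithm is a standard illustration of the power of randomness, because a deterministic algorithm in which the path of a packet depends only on its endpoints needs $\Omega(\sqrt N/\log N)$ steps~\cite{BH,KKT}.

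A deterministic algorithm that reacts to the traffic can do much better. Batcher's sorting network~\cite{Batcher} routes in $O(\log^2N)$ steps. The Sharesort algorithm of Cypher and Plaxton~\cite{CP} takes $O(\log N(\log\log N)^2)$ steps, and a version with precomputed tables takes $O(\log N\log\log N)$ steps (see also~\cite[Chapter 3]{Leighton}). This left open whether randomness is needed at all for routing in $O(\log N)$ steps. We show that it is not.

\subsection{Derandomization}

Adleman's argument~\cite{Adleman} repeats a randomized algorithm until one random string works for all inputs. There are $N!$ permutations, so an error bound of $N^{-O(1)}$ calls for $\Omega(N)$ repetitions. Grossman and Moshkovitz~\cite{GM} observed that the union bound may range over short {\em sketches} of the input, provided that a verifier who sees only the sketch can certify that the random string is good.

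We apply this idea to the congestion. Send several copies of each packet along random routes, and drop the copies that reach an overloaded place. Each overloaded place absorbs many copies, so there are few such places. Their list is our sketch. To certify that a packet arrives, a verifier needs only the sketch, the random string, and the endpoints of that one packet. A union bound then gives a random string for which, on every input, the packets that lose all of their copies are no more numerous than the overloaded places.

\subsection{Amplification}

Suppose that a $2^{-\kappa}$ fraction of the nodes hold packets. The idle nodes allow a subcube of dimension $O(\kappa)$ to act as a single switch. One round of the above scheme, with these switches as the places, takes $O(\log N)$ steps and multiplies $\kappa$ by a constant. Iterating takes about $\log\log N$ rounds, which gains nothing over Sharesort.

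The loss comes from restarting a failed packet at its source. We instead cut the route into $m$ segments, and send fresh copies in each segment. Copies that get through continue at once. A packet that loses all its copies, a {\em straggler}, is handed to a second algorithm that starts from the beginning of the current segment. The failure therefore costs it only an $O(1/m)$ fraction of the travel time.

We pay for this by spreading copies $m$ times, which is affordable only if they are spread within small subcubes. A subcube may then be overloaded as a whole. We treat it as one overloaded place in a coarser sketch, and apply the same step recursively. The overheads at the different scales form a convergent series.

\subsection{Ports, Tables and Local Computation}\label{ss:model}

Let $N=2^d$. The hypercube $Q_d$ has node set $\bits^d$, and two nodes are adjacent if they differ in one coordinate. Time is synchronous. In one {\em step} every node may send, along each of its edges, one packet and $O(\log N)$ control bits. This is known as the all-port model. Local computation and storage are not charged.

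Our algorithm uses tables that depend only on $d$, and we prove their existence by the probabilistic method. Some of them have an entry for each of the $N$ destinations. Since local computation is free, the nodes can find the same tables by exhaustive search, without communicating.

Sharesort needs less from the network: it uses one edge per node per step, its local computation is light, and it also sorts. We do not improve on it under those restrictions. However, we know of no bound better than $O(\log N\log\log N)$ in the model considered here.

\subsection{Main Result}

\begin{theorem}\label{t:main}
There is a deterministic algorithm, in the model of Section~\ref{ss:model}, that given packets with distinct sources and distinct destinations on the $N$-node hypercube, delivers all of them in $O(\log N)$ steps.
\end{theorem}

The algorithm has three phases, each of $O(d)$ steps. The first leaves at most $N/d^{74}$ packets undelivered. The second leaves at most $N/2^{\Omega(d/\log^2d)}$. The third delivers the rest. We make no attempt to optimize constants.

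\subsection{Previous Work}

Deterministic routing in $O(\log N)$ steps is known on networks built from expanders, through the AKS sorting network~\cite{AKS,Leighton85} and Upfal's multibutterfly~\cite{Upfal}. The direct simulation of these networks on the hypercube costs a factor of $\log N$. On the hypercube itself, Nassimi and Sahni~\cite{NS} sort $N^{1-\varepsilon}$ items in $O(\varepsilon^{-1}\log N)$ steps. We use their algorithm and Sharesort as subroutines. Plaxton and Suel~\cite{PS} proved a super-logarithmic lower bound on the depth of shuffle-unshuffle sorting networks. It concerns comparator networks, and does not apply to our algorithm.

Several of our ingredients have earlier sources. Placing copies according to a fixed random-like graph goes back to the shared memory simulation of Upfal and Wigderson~\cite{UW}. Zuzic, Haeupler and Roeyskoe~\cite{ZHR} use a union bound to show that a few fixed random paths per pair of nodes suffice for every demand. They lose poly-logarithmic factors, and the choice among the paths is made with knowledge of the whole demand. The counting in Theorem~\ref{t:sketch} is that of the usual existence proof for dispersers~\cite{Sipser}. The hubs in Section~\ref{s:dense} follow the embedding of a dilated butterfly in the hypercube by Aiello, Leighton, Maggs and Newman~\cite{ALMN}.

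\section{Preliminaries}

\subsection{Conventions}

Logarithms are in base $2$. Throughout, $d$ is larger than a suitable absolute constant (for smaller $d$ use Sharesort), and
$$\lambda=\ceil{\log d},\qquad \Delta=\ceil{d/\lambda^3}.$$
Nodes of a cube are ordered lexicographically and identified with integers. The {\em name} of a packet is its destination in $\bits^d$.

We allow a message to contain an absolute constant number of packets. Slowing down the final algorithm by this constant restores the model. Our protocols make {\em copies} of packets. Every copy is made from one earlier copy, so we can speak of the descendants of a copy, among which we count the copy itself.

\begin{lemma}[Acknowledgement]\label{l:ack}
Suppose that after a protocol of $T$ steps some copies are flagged by the nodes that hold them. In $T$ more steps, using the same edges, every node that held a copy at the start can learn whether this copy has a flagged descendant.
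\end{lemma}
\begin{proof}
Go over the steps in reverse order. For each copy that crossed an edge in a step, the receiver returns one bit that says whether it has a flagged descendant. The receiver knows this bit, since it has already heard about all the copies it sent in later steps.
\end{proof}

\subsection{Standard Operations}

A {\em sweep} on $Q_n$ is a sequence of $n$ steps that use the dimensions one at a time, in increasing or in decreasing order. An {\em item} is a packet together with $O(d)$ bits. The following facts are known; for the first three see~\cite[Chapter 3]{Leighton}.

\begin{lemma}[Standard operations]\label{l:standard}
Let $2\le n\le d$, and suppose that every node of $Q_n$ holds at most one item. The following can be done deterministically.
\begin{enumerate}
\item {\em Prefix computation.} All prefixes of an associative operation on $O(d)$-bit values can be computed in $O(1)$ sweeps. This includes counting, broadcasting, and ranking items within runs of equal keys.
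\item {\em Fixed permutation.} For any permutation $\pi$ of the nodes that is known in advance, the item at $v$ can be moved to $\pi(v)$, for all $v$, in two sweeps (Bene\v{s} routing).
\item {\em Monotone routing.} If the items carry distinct addresses that appear in increasing order, they can be moved to these addresses in $O(1)$ sweeps. In particular, they can be {\em packed} into consecutive nodes.
\item {\em Sparse sorting~\cite{NS}.} At most $2^{(1-\varepsilon)n}$ items can be sorted in $O(n/\varepsilon)$ steps.
\item {\em Sharesort~\cite{CP}.} Up to $2^n$ items can be sorted in $O(n\log^2n)$ steps.
\end{enumerate}
\end{lemma}

\begin{lemma}[Staggering]\label{l:stagger}
Any $K$ independent tasks on $Q_n$, each consisting of $O(1)$ sweeps, can be performed together in $O(K+n)$ steps.
\end{lemma}
\begin{proof}
Perform the first sweep of all tasks, then the second, and so on. Each time, start task $i$ with a lag of $i$ steps. In any step a dimension is used by at most one increasing sweep and one decreasing sweep.
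\end{proof}

\section{Derandomization by Sketching the Congestion}\label{s:sketch}

We adapt the oblivious verifiers of~\cite{GM} in two ways. Our verifier judges one packet at a time, and it may reject a few. In addition, the conclusion holds for all sketches at once, so we may apply it to a sketch that depends on the random string.

\begin{definition}[Packet verifier]
Let $\mathcal P$ be a set of at most $2^{2d}$ {\em packet descriptions}. Some subsets of $\mathcal P$ are called {\em admissible}, and every subset of an admissible set is admissible. Let $\mathcal S$ be a set of binary strings, called {\em sketches}, and let $\omega$ be a random string. A {\em packet verifier} is a deterministic procedure that accepts or rejects a description $p\in\mathcal P$, given a sketch $F\in\mathcal S$ and $\omega$, such that for every $F\in\mathcal S$ and every admissible $U$,
$$\Pr_\omega\left[\text{all $p\in U$ are rejected given $F$ and $\omega$}\right]\le 2^{-6d\card U}.$$
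\end{definition}

\begin{theorem}[Short sketches reject few packets]\label{t:sketch}
For every packet verifier there is a fixed $\omega$ such that for every sketch $F$ and every admissible $U$, at most $\mathrm{len}(F)/(2d)$ members of $U$ are rejected. Here $\mathrm{len}(F)$ is the length of $F$ in bits.
\end{theorem}
\begin{proof}
For $q\ge1$, there are fewer than $2^{2dq}$ sketches of length less than $2dq$, and at most $2^{2dq}$ admissible sets of size $q$. The probability that for some $q$, some such sketch and some such set, the whole set is rejected is at most $\sum_{q\ge1}2^{4dq-6dq}<1$. Fix $\omega$ for which this does not happen. Given $F$, take $q=\floor{\mathrm{len}(F)/(2d)}+1$. No admissible set contains $q$ rejected descriptions.
\end{proof}

In two of our three applications the sketch is a list of places, each written with $2d$ bits. The theorem then says that there are no more rejected packets than places on the list.

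\section{Amplification by Rerouting Stragglers}\label{s:routers}

This section constructs protocols that bring packets to the correct subcube, and that fail only at a small number of subcubes.

\subsection{Routers}

Let $h\ge1$ and $w\ge2$ with $h+w\le d$. Write the nodes of $Q_{h+w}$ as pairs $(u,x)\in\bits^h\times\bits^w$. The nodes with first component $u$ form the {\em bundle} $u$. We call $h$ the {\em length} and $w$ the {\em width}. A {\em cell} is a pair $(\ell,u)$ with $0\le\ell\le h$.

An input has at most one packet per node. Each packet carries a {\em target} $t\in\bits^h$, and the targets are arbitrary. The {\em route} of a packet that starts in bundle $s$ consists of the cells
$$(\ell,\;t_1\cdots t_\ell\, s_{\ell+1}\cdots s_h),\qquad \ell=0,\ldots,h.$$
In the next definition $a$ is the absolute constant fixed in the proof of Lemma~\ref{l:basic}.

\begin{definition}[Router]\label{d:router}
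A {\em router} of width $w$, {\em waste} $j\ge0$, {\em growth} $r\ge0$ and {\em delay} $L$ consists of a deterministic protocol for every length $1\le h\le d-w$. The protocol runs for at most $ah+L$ steps. At its end the nodes declare some of the copies they hold {\em delivered}, and some {\em stranded} at specified cells. On every input with $M$ packets:
\begin{enumerate}
\item A delivered copy is in its target bundle. Every node holds at most one delivered copy, and every packet has at most $2^r$ delivered copies.
\item If a copy is stranded at $(\ell,u)$, then it is held in bundle $u$, and $(\ell,u)$ is on its route.
\item Every packet has a copy that is delivered or stranded.
\item Copies are stranded at no more than $M2^{j-w}$ distinct cells.
\end{enumerate}
\end{definition}

Thus it takes $2^{w-j}$ packets, on average, to spoil a bundle of $2^w$ nodes. The bound in item 4 is linear in $M$, so it also holds in total when a router runs on several disjoint subcubes. All our routers share the same constant $a$, and all overhead is charged to the delay.

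\begin{lemma}[Basic router]\label{l:basic}
For every $2\le w<d$ there is a router of width $w$, waste $w/2$, growth $0$ and delay $aw$.
\end{lemma}
\begin{proof}
Cut the $h$ coordinates into consecutive blocks of size $\floor{w/2}$, the last possibly smaller, and correct one block at a time. Before each block, every bundle counts its active packets. If there are more than $2^{w/2}$, it strands them all at their current cell, and they stop being active.

Consider a block of $c\le w/2$ coordinates. A subcube spanned by the block and by the last $w$ coordinates holds at most $2^{c+w/2}$ active packets. This number is at most $2^{2(c+w)/3}$, so we can sort them in $O(w)$ steps by the bits of their targets in the block. It is also at most $2^w$, so we can send the $q$'th packet with bits $v$ to the $q$'th node of the bundle with bits $v$. This is a monotone routing. After the last block the active packets are declared delivered.

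There are at most $1+3h/w$ blocks, and each takes $O(w)$ steps. Fix $a$ so that the total is at most $a(h+w)$. A packet is stranded at most once, and a cell that strands packets strands more than $2^{w/2}$ of them. This gives item 4.
\end{proof}

\subsection{Composing Two Routers}

We now combine a narrow router $A$ of small waste with a wide router $B$ of large waste. The result is wide and has small waste. The router $B$ sees only the stragglers of $A$, and its delay is paid only once.

\begin{lemma}[Composition]\label{l:compose}
Let $1\le m\le d$, $W<d$ and $2\le w\le W-4\lambda$ be integers. Let $A$ be a router of width $w$, waste $j_A$, growth $r_A$ and delay $L_A$. Let $B$ be a router of width $W-2\lambda$, waste at most $w$, growth $r_B$ and delay $L_B$. Then there is a router of width $W$ with
$$\text{waste }\; j_A+m(r_A+9\lambda),\qquad \text{growth }\; r_B+m(r_A+9\lambda),$$
$$\text{delay }\; L_B+O\big(d/m+m(L_A+W)\big).$$
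The hidden constant is absolute.
\end{lemma}

We first describe the protocol for length $h$. Let $h_0=\ceil{h/m}$ and $\ell_k=\min\{kh_0,h\}$. {\em Segment} $k$ consists of the coordinates $\ell_{k-1}+1,\ldots,\ell_k$. We consider only the non-empty segments, of which there are at most $m$.

The first $2\lambda$ of the last $W$ coordinates split the cube into $2^{2\lambda}\ge2m$ {\em parts}, each of length $h$ and width $W-2\lambda$. Segment $k$ uses parts $k$ and $m+k$. Set
$$D=2^{2\lambda},\qquad S=2^{W-4\lambda},\qquad Y=S/2^w.$$
Within a part, we index the nodes of a bundle by $(i,x)$, where $0\le i<D$ and $0\le x<S$. The node $(i,x)$ belongs to the {\em layer} $(i,y)$, where $y=\floor{x/2^w}<Y$. Each layer is a cube of length $h$ and width $w$. A {\em narrow cell} is a tuple $(i,y,\ell,u)$, and it lies {\em above} the cell $(\ell,u)$.

The copies that enter a segment are called its {\em anchors}. The anchors of the first segment are the input packets. Figure~\ref{f:compose} describes one segment. It uses permutations $\pi_{k,u,i}$ of $\{0,\ldots,S-1\}$ that we fix below.

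\begin{figure}[th]
\begin{framed}
\noindent\textsc{Route-Segment}$(k)$
\begin{enumerate}
\item If bundle $u$ has more than $S/2$ anchors, strand them at $(\ell_{k-1},u)$. Otherwise, pack them into the nodes $(0,x)$, $x<S/2$, of bundle $u$ in part $k$.
\item For every $i<D$, send a copy of the anchor at $(0,x)$ in bundle $u$ to $(i,\pi_{k,u,i}(x))$.
\item Run $A$ on segment $k$, in every subcube obtained by fixing the layer and the coordinates of $u$ outside the segment.
\item Move the copies delivered by $A$ to part $k+1$, and start \textsc{Route-Segment}$(k+1)$ with them as anchors, {\em concurrently with Steps 5--7}. In the last segment, declare them delivered instead.
\item Call a cell {\em heavy} if $A$ stranded copies at more than $Y/(4(d+1))$ narrow cells above it. Copies that $A$ stranded above a heavy cell are declared stranded at that cell. The other copies that $A$ stranded are dropped.
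\item Acknowledge the copies delivered by $A$ and those declared stranded in Step 5. An anchor that was packed in Step 1 and receives no acknowledgement is a {\em straggler}.
\item Move the stragglers to part $m+k$. Run $B$ there on the coordinates $\ell_{k-1}+1,\ldots,h$, and adopt its declarations.
\end{enumerate}
\end{framed}
\caption{One segment of the composed router. The next segment does not wait for the acknowledgements, and duplicate copies are not removed.}\label{f:compose}
\end{figure}

Let $f_k$ be the number of narrow cells at which $A$ strands copies in segment $k$.

\begin{lemma}[Few stragglers]\label{l:stragglers}
The permutations $\pi_{k,u,i}$ can be fixed so that on every input, segment $k$ has at most $f_k$ stragglers.
\end{lemma}
\begin{proof}
Fix $k$, and let $\omega$ consist of independent uniform permutations $\pi_{k,u,i}$. A description is a triple $(u,x,t)$ that gives the bundle, the position $x<S/2$ and the target of an anchor. A set of descriptions is admissible if its pairs $(u,x)$ are distinct. A sketch is a list of narrow cells, with at most $Y/(4(d+1))$ of them above any one cell. Each narrow cell is written with $2d$ bits. The verifier rejects $(u,x,t)$ if for every $i<D$ the list has a narrow cell that is in the layer of $(i,\pi_{k,u,i}(x))$ and lies above a cell of the anchor's route in segment $k$.

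Fix a sketch and an admissible set $U$, and reveal the $D\card U$ relevant values $\pi_{k,u,i}(x)$ one at a time. A route has at most $d+1$ cells. So, for a given description and a given $i$, at most $Y/4$ layers $(i,y)$ have a listed narrow cell above the route. These layers account for at most $S/4$ values. The next value is uniform over at least $S/2$ possibilities, and hence it falls in one of these layers with probability at most $1/2$. All of $U$ is therefore rejected with probability at most $2^{-D\card U}\le2^{-6d\card U}$. Fix $\omega$ by Theorem~\ref{t:sketch}.

Now consider any run. List the narrow cells at which $A$ stranded copies and which do not lie above a heavy cell. This list is a sketch, and it has at most $f_k$ entries. By item 3 of Definition~\ref{d:router}, each of the $D$ copies of a straggler has a descendant that $A$ stranded at a listed narrow cell. So all stragglers are rejected. They form an admissible set, and the lemma follows.
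\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:compose}]
We check the requirements of Definition~\ref{d:router} in turn.

\medskip\noindent{\em Delivered and stranded copies.}
The routes in the runs of $A$ and $B$ are portions of the original routes, which gives item 2. Every anchor has a descendant that is declared stranded, or a descendant that is delivered by $A$, or else it is passed to $B$. Item 3 follows by induction over the segments.

Delivered copies come from the last run of $A$ and from the runs of $B$. They are in their target bundles. These runs occupy different parts, so a node holds at most one delivered copy. Let
$$K=(D2^{r_A})^m=2^{m(r_A+2\lambda)}.$$
An anchor either has at most $D2^{r_A}$ descendants delivered by $A$, or has none and yields at most $2^{r_B}$ copies delivered by $B$. Hence a packet has at most $K2^{r_B}$ delivered copies. This gives item 1 with the stated growth.

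\medskip\noindent{\em Waste.}
Segment $k$ has at most $M(D2^{r_A})^{k-1}$ anchors. Thus at most $MK$ copies enter $A$ in this segment, and $f_k\le MK2^{j_A-w}$. The segment strands copies at three kinds of cells:
\begin{itemize}
\item Step 1 contributes at most $2MK/S$ cells.
\item The number of heavy cells is at most $4(d+1)f_k/Y\le4(d+1)MK2^{j_A}/S$.
\item By Lemma~\ref{l:stragglers}, at most $f_k$ copies enter $B$. Since $B$ has waste at most $w$, it contributes at most $f_k2^{w-(W-2\lambda)}\le MK2^{j_A}/S$ cells.
\end{itemize}
Summing over the segments and using $m(4d+7)\le2^{3\lambda}$, the number of cells is at most
$$m(4d+7)\,MK2^{j_A}/S\;\le\;M\,2^{\,j_A+m(r_A+2\lambda)+7\lambda-W}.$$
This gives item 4 with the stated waste.

\medskip\noindent{\em Delay.}
Steps 1, 2 and 4 take $O(W)$ steps by Lemma~\ref{l:standard}. So we can allot the same time $\tau=ah_0+L_A+O(W)$ to Steps 1--4 of every segment.

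In Step 5, the $2^w$ nodes that share a bundle and a layer first compute the set of levels $\ell$ at which they hold stranded copies. This is an OR of $(d+1)$-bit vectors. Then, for each of the at most $h_0+1$ levels, every bundle counts within part $k$ the layers that report this level. By Lemma~\ref{l:stagger} this takes $O(h_0+W)$ steps. Step 6 takes at most $\tau$ steps by Lemma~\ref{l:ack}.

Hence the run of $B$ for segment $k$ can start at time $k\tau+\tau'$, where $\tau'=O(h_0+L_A+W)$ does not depend on $k$. It ends by time
$$k\tau+\tau'+a\big(h-(k-1)h_0\big)+L_B\;=\;ah+L_B+O\big(h_0+m(L_A+W)\big).$$
Since $h_0\le2d/m$, this is the stated delay.

\medskip\noindent{\em Message sizes.}
Step 1 of the first segment ends before anything else begins. After it, the edges inside a part serve one task at a time. The moves in Steps 4 and 7 change only the $2\lambda$ coordinates of the part index, one per step, so they use edges that no run of $A$ or $B$ uses. Each move puts at most one copy on an edge, and at most two moves are in progress at any time. A copy carries only its packet and its target from one operation to the next, since the rest of the context is determined by the node and the time. Hence the bound on the size of a message does not increase when compositions are nested.
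\end{proof}

\subsection{A Chain of Routers}

We first apply Lemma~\ref{l:compose} with a basic router as $A$, and recurse on $B$. The waste allowed to $B$ increases by a constant factor each time.

\begin{lemma}[Chain]\label{l:chain}
Let $2\le W<d$ and $j\ge72\lambda$ be integers, and let $g=1+\max\{0,\log(W/j)\}$. There is a router of width $W$, waste $j$, growth $O(\lambda g\sqrt{d/W})$ and delay $O(d\lambda/j+g\sqrt{dW})$.
\end{lemma}
\begin{proof}
Let $j_0=j$, $j_{i+1}=\ceil{3j_i/2}$ and $W_i=W-2\lambda i$. Let $q$ be the first index with $W_q\le2j_q$. Then $q=O(g)$ and $W_q\ge2$. For $i=q,\ldots,0$ we construct a router $R_i$ of width $W_i$ and waste $j_i$. For $R_q$ we take the basic router.

Let $m=\ceil{\sqrt{d/W}}$. For $i<q$, apply Lemma~\ref{l:compose} with the basic router of width $j_{i+1}$ as $A$, with $R_{i+1}$ as $B$, and with
$$m_i=\min\{m,\floor{j_i/(72\lambda)}\}$$
segments. The lemma applies because $j_{i+1}\le2j_i-4\lambda\le W_i-4\lambda$. The resulting waste is at most $j_{i+1}/2+9\lambda m_i\le(3j_i+1)/4+j_i/8\le j_i$.

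The growth of $R_0$ is at most $9\lambda mq$. Its delay is $O(W)+\sum_{i<q}O(d/m_i+mW)$. We have $1/m_i\le1/m+144\lambda/j_i$, and the $j_i$ increase geometrically. So the delay is $O(d\lambda/j+g(d/m+mW))$, as claimed.
\end{proof}

\subsection{A Router of Linear Width}

For width $\Omega(d)$ and waste $o(d)$, the factor $g$ makes the chain too slow. We remove it by recursing on $A$ as well, so that each chain spans only a short range of widths.

\begin{lemma}[Wide router]\label{l:wide}
There is an absolute constant $0<\xi_0\le1/4$ such that the following holds. For every integer $2\le W\le\xi_0d$, writing $\xi=W/d$, there is a router of width $W$, waste $\Delta+\xi\sqrt d$, growth $\xi\sqrt d$ and delay $d\xi^{1/3}$.
\end{lemma}
\begin{proof}
We use induction on $W$. The hidden constants below do not depend on $\xi_0$. We choose $\xi_0$ small in terms of them, and then take $d$ large.

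If $W\le2\Delta$ we use the basic router, whose delay is $ad\xi\le d\xi^{1/3}$. Otherwise $\xi>\lambda^{-3}$. Let $w=\floor{d\xi^4}$, so $W/w\le2\xi^{-3}$. Consider the chain of Lemma~\ref{l:chain} with waste $j=\max\{w,\Delta\}$ and with width $W$ or $W-2\lambda$. It has $g=O(\log(1/\xi))$ and $d\lambda/j\le\lambda^4$. Hence it has
\begin{equation}\label{e:chain}
\text{growth }\lambda^{O(1)}\qquad\text{and}\qquad\text{delay }O\big(d\sqrt\xi\log(1/\xi)\big).
\end{equation}
Note that $\lambda^{O(1)}\le\xi\sqrt d/4$ for large $d$, and that $O(d\sqrt\xi\log(1/\xi))\le d\xi^{1/3}$ for small $\xi_0$. So if $w\le\Delta$, the chain of width $W$ is the desired router.

Suppose that $w>\Delta$. Let $A$ be the router of width $w$ given by the induction hypothesis. It has waste at most $\Delta+\xi^4\sqrt d$, growth $r_A\le\xi^4\sqrt d$ and delay at most $d\xi^{4/3}$. Let $B$ be the chain of width $W-2\lambda$ and waste $w$. Since $w\le W-4\lambda$, we can compose them with $m=\ceil{\xi^{-1/2}}$ segments. We have
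$$m(r_A+9\lambda)\le2\xi^{7/2}\sqrt d+\lambda^{O(1)}\le\xi\sqrt d/2.$$
Together with~\eqref{e:chain}, this gives the stated waste and growth. The delay is
$$O\big(d\sqrt\xi\log(1/\xi)\big)+O\big(d\sqrt\xi+\xi^{-1/2}(d\xi^{4/3}+d\xi)\big)=O\big(d\sqrt\xi\log(1/\xi)\big)\le d\xi^{1/3}.\qedhere$$
\end{proof}

\section{From Dense Instances to Sparse Instances}\label{s:dense}

The routers of Section~\ref{s:routers} are useful only when most nodes are idle. The first phase of the algorithm creates this situation. It is the most direct application of Theorem~\ref{t:sketch}, and it needs no routers.

\subsection{A Randomized Algorithm With Many Copies}

Let $\Lambda$ be the power of two with $d/4<\Lambda\le d/2$. We send $24\Lambda$ copies of every packet, in $24$ consecutive batches of $\Lambda$ copies. Each copy index $i$ has two permutations $\pi_i,\sigma_i$ of $\bits^d$. Copy $i$ of a packet with source $s$ and name $t$ is first moved to $x=\pi_i(s)$. It then follows the positions
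$$z^\ell=y_1\cdots y_\ell\,x_{\ell+1}\cdots x_d,\qquad\ell=0,\ldots,d,$$
where $y=\sigma_i(t)$. Finally it is moved from $y$ to $t$. The first and last moves are fixed permutations, and take $O(d)$ steps per batch by Lemma~\ref{l:stagger}.

For the middle part, a copy is kept at a {\em hub} next to its position, which lets $\Lambda$ positions pool their edges. We handle the first $\ceil{d/2}$ coordinates and then the remaining ones. While one half is being corrected, pick a set $H$ of $\Lambda$ coordinates in the other half. Identify both $H$ and the indices of the batch with $\bits^{\log\Lambda}$. The {\em color} of a node $z$ is the XOR of all $b\in H$ with $z_b=1$.

Among the neighbors of $z$ along the dimensions in $H$, exactly one has color $i$. Denote it by $\mathrm{hub}_i(z)$. A node of color $i$ equals $\mathrm{hub}_i(z)$ for exactly $\Lambda$ nodes $z$. Flipping a coordinate outside $H$ commutes with $\mathrm{hub}_i$. The protocol for one half is in Figure~\ref{f:half}, where $e_b$ denotes the $b$'th unit vector.

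\begin{figure}[th]
\begin{framed}
\noindent\textsc{Route-Half}
\begin{enumerate}
\item Move every copy of index $i$ from its position $z$ to $\mathrm{hub}_i(z)$. A hub that holds more than $8\Lambda$ copies drops them all.
\item For each coordinate $\ell$ of the half, in order:
\begin{enumerate}
\item Every hub $v$ sends the copies that must flip coordinate $\ell$ to $v\oplus e_\ell$. It uses the paths $v\to v\oplus e_b\to v\oplus e_b\oplus e_\ell\to v\oplus e_\ell$ for $b\in H$, with at most $8$ copies on each.
\item A hub that now holds more than $8\Lambda$ copies drops them all.
\end{enumerate}
\item Return every surviving copy from its hub to its current position.
\end{enumerate}
\end{framed}
\caption{Correcting half of the coordinates for one batch. The hubs of the $q$'th color run Step 2 with a lag of $q$ iterations.}\label{f:half}
\end{figure}

An iteration of Step 2 takes $O(1)$ steps. Indeed, the first edge of a path determines the hub $v$, and so does the last edge. For the middle edge, the lags ensure that only one color is correcting coordinate $\ell$, and the tail of the edge has only one $H$-neighbor of that color. In Steps 1 and 3 an edge carries at most $8\Lambda$ copies, since a position never holds more than $8\Lambda$ copies of one index. After both halves, the surviving copies of one index are at distinct nodes, because the names are distinct. So the whole protocol takes $O(d)$ steps.

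\subsection{A Sketch and a Verifier}

\begin{lemma}\label{l:dense-round}
For every integer $M$ with $2^{d-74\lambda}\le M\le N$ there is a deterministic protocol of $O(d)$ steps that, given at most $M$ packets with distinct sources and distinct names, delivers all but at most $M/\sqrt d$ of them. Every source learns whether its packet was delivered.
\end{lemma}
\begin{proof}
We run the protocol above and acknowledge the copies that arrive. It remains to fix the permutations. Let $\omega$ consist of independent uniform $\pi_i$ and $\sigma_i$.

A {\em jam} is an occasion on which a hub drops its copies. It is specified by the copy index, the half, the level $\ell$ and the hub, so there are $24\Lambda(d+2)(N/\Lambda)=24(d+2)N$ possible jams. A jam removes more than $8\Lambda$ copies, so a run has at most $M/(8\Lambda)$ jams of each index. A sketch is any set of possible jams that obeys this bound. Such a set has at most $3M$ elements, and hence there are at most $(8e(d+2)N/M)^{3M}$ sketches. We encode them with $O(M\lambda)$ bits.

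A description is a pair $(s,t)$. A set of descriptions is admissible if it has at most $N/2$ members, with distinct sources and distinct names. The verifier rejects $(s,t)$ if each of its $24\Lambda$ copies meets a jam of the sketch.

If $x$ and $y$ are independent and uniform, then every $z^\ell$ is uniform, and copy $i$ meets a given jam of index $i$ with probability $\Lambda/N$. It meets some jam of the sketch with probability at most $M/(8N)\le1/8$. Now reveal the pairs $(\pi_i(s),\sigma_i(t))$ for an admissible set $U$ one at a time. Each is uniform over at least $N^2/4$ possibilities, so the conditional probability of meeting a jam is at most $1/2$. All of $U$ is rejected with probability at most $2^{-24\Lambda\card U}\le2^{-6d\card U}$.

Fix $\omega$ by Theorem~\ref{t:sketch}. In any run, every undelivered packet is rejected when the sketch is the set of jams of that run. So an admissible set contains at most $O(M\lambda/d)\le M/\sqrt d$ undelivered packets. Since $M/\sqrt d+1\le N/2$, this bounds the total number of undelivered packets.
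\end{proof}

Applying Lemma~\ref{l:dense-round} a constant number of times gives the first phase.

\begin{lemma}[First phase]\label{l:phase1}
In $O(d)$ steps one can deterministically deliver all but at most $2^{d-74\lambda}$ of the packets. The others remain at their sources.
\end{lemma}

\section{Routing Sparse Instances}\label{s:sparse}

\subsection{Routing as Sorting in Several Orders}

It is enough to sort the packets by name. Any fixed order on the names will do, and different packets may be sorted in different orders. This freedom lets us hash the names.

\begin{definition}[Layout]
A {\em layout} for $Q_n$ assigns a label to every node, and a linear order on the names $\bits^d$ to every label. A placement of copies, at most one per node, {\em respects} the layout if for every label the copies on the nodes with that label, read in the order of the nodes, have names that are non-decreasing in the order of that label.
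\end{definition}

\begin{lemma}\label{l:layout}
Fix a layout for $Q_d$ with at most $d$ labels. Given a placement that respects it, a copy of each name in the placement can be brought to its destination in $O(d)$ steps.
\end{lemma}
\begin{proof}
Consider one label. By a prefix computation, delete every copy that has the same name as the previous copy with this label. Send each remaining copy to the node whose index is the rank of its name among all of $\bits^d$, in the order of the label. This is a monotone routing. Then apply the fixed permutation that maps ranks to names. These are $O(1)$ sweeps per label, and we apply Lemma~\ref{l:stagger}.
\end{proof}

\subsection{Hashing Names to Bundles}

A router may strand many packets, but only at few cells. If the routes are random, then they are likely to miss those cells. The next lemma derandomizes this observation. We allow repeated names, since routers create duplicates.

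\begin{lemma}[Hashing]\label{l:hash}
Let $R$ be a router of width $W$, waste $j$ and delay $L$. Let $n\le d$, let $D$ be a power of two, and suppose that $h=n-W-\log(2D)\ge1$ and
\begin{equation}\label{e:hash}
D\cdot\big(\kappa-j-\log(4D)\big)\ge6d.
\end{equation}
Divide the first half of $Q_n$ into $D$ parts, each a cube of length $h$ and width $W$. There are functions $g_1,\ldots,g_D:\bits^d\to\bits^h$ and a deterministic protocol of $O(n+L)$ steps with the following behavior.

The input consists of at most $2^{n-\kappa}$ packets at distinct nodes of $Q_n$, at most $\mu$ of which share any one name. For every $i$, the protocol runs $R$ in part $i$ on one copy of each packet, where a packet named $t$ has target $g_i(t)$. At most $\mu2^{n-W}$ packets {\em fail}, meaning that they have no delivered copy in any part. At the end the failed packets are at distinct nodes of the first half, and these nodes know that they failed.
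\end{lemma}
\begin{proof}
By~\eqref{e:hash} we have $\kappa\ge\kappa-j>\log(4D)$, so the packets fit in half of a part. Pack them into the first half of the first part. Copy the packet at position $x$ to position $\pi_i(x)$ of part $i$, where $\pi_i$ is a fixed permutation of the part. Run $R$ in every part, and acknowledge the delivered copies. This takes $O(n+L)$ steps.

In each part, $R$ strands copies at no more than
$$\varphi=2^{n-\kappa+j-W}=2^h\cdot2D\cdot2^{j-\kappa}\le2^h$$
cells. A sketch is a list of at most $\varphi$ cells from each part, where a cell and the index of its part are written with $2d$ bits. A description is a pair $(x,t)$ of a position in the first half of a part and a name. A set is admissible if its positions are distinct and its names are distinct. Let $\omega$ consist of independent uniform permutations $\pi_i$ and functions $g_i$. The verifier rejects $(x,t)$ if for every $i$ the route from the bundle of $\pi_i(x)$ to $g_i(t)$ contains a listed cell of part $i$.

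A route with independent uniform endpoints contains a given cell with probability $2^{-h}$. Reveal the pairs $(\pi_i(x),g_i(t))$ for an admissible set $U$ one at a time. The value $g_i(t)$ is uniform and independent of the rest, and $\pi_i(x)$ is uniform over at least half of the part. So the conditional probability of meeting a listed cell is at most $2\varphi2^{-h}=4D\cdot2^{j-\kappa}$. By~\eqref{e:hash}, all of $U$ is rejected with probability at most $2^{-6d\card U}$.

Fix $\omega$ by Theorem~\ref{t:sketch}. In any run, take as the sketch the cells at which copies were stranded. A failed packet has a stranded copy in every part, so it is rejected. Choosing one failed packet for each name that has one gives an admissible set. Hence the failed packets have at most $D\varphi\le D2^h\le2^{n-W}$ distinct names.
\end{proof}

\subsection{Delivering All but an Almost Exponentially Small Fraction}

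\begin{lemma}[Second phase]\label{l:phase2}
Given at most $2^{d-74\lambda}$ packets with distinct names at distinct nodes, in $O(d)$ steps one can deterministically deliver all but at most $2^{d-\ceil{d/\lambda^2}}$ of them. The others are left at distinct nodes.
\end{lemma}
\begin{proof}
Let $W=\ceil{d/\lambda^2}$, and let $R$ be the chain of Lemma~\ref{l:chain} with width $W$ and waste $j=72\lambda$. Here $g=O(\lambda)$ and $\sqrt{dW}=O(d/\lambda)$, so its delay is $O(d)$. Apply Lemma~\ref{l:hash} with $n=d$, $\kappa=74\lambda$, $\mu=1$, and the power of two $D$ with $d/2<D\le d$. Condition~\eqref{e:hash} holds since $D(\lambda-2)\ge6d$. At most $2^{d-W}$ packets fail, and we set them aside.

Sort the delivered copies in every bundle by name, using Sharesort. This takes $O(W\log^2W)=O(d)$ steps. Give label $i$ to the nodes of part $i$, and for this label order the names $t$ lexicographically by $(g_i(t),t)$. The nodes outside the parts hold no delivered copies, and get label $1$. The delivered copies respect this layout, and Lemma~\ref{l:layout} completes the proof.
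\end{proof}

\subsection{Delivering the Remaining Packets}

We now hash with routers whose width is a constant fraction of the dimension. The failed packets are then few enough for sparse sorting. The bundles are too large for Sharesort, so we recurse in them. Thanks to the second phase, each level of the recursion needs only $O(\lambda^3)$ hash functions, which keeps the number of labels below $d$.

Let $\xi_0$ be the constant of Lemma~\ref{l:wide}. Define
$$n_0=d,\qquad n_{i+1}=\floor{\xi_0n_i},\qquad\kappa_i=\ceil{d/\lambda^2}-i\Delta.$$
Let $I$ be the first index with $n_I\le d/\lambda^2$. Then $I=O(\log\lambda)$, and for all $i\le I$ we have $n_i=\Omega(d/\lambda^2)$ and $\kappa_i\ge\Delta$. Let $D$ be the power of two with $12\lambda^3\le D<24\lambda^3$.

For $i<I$, let $R_i$ be the router of Lemma~\ref{l:wide} of width $W=n_{i+1}$, with one extra step at its end: a bundle $u$ with more than $2^{W-\kappa_{i+1}}$ delivered copies declares them stranded at $(h,u)$ instead. The growth is at most $\sqrt d$, so on $M$ packets this adds at most $M2^{\sqrt d+\kappa_{i+1}-W}$ cells with stranded copies. The original waste is at most $\Delta+\sqrt d\le\kappa_{i+1}+\sqrt d$. Hence $R_i$ is a router with
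$$\text{waste }\;\kappa_{i+1}+\sqrt d+1,\qquad\text{growth }\;\sqrt d,\qquad\text{delay }\;d\,(n_{i+1}/d)^{1/3}+O(n_{i+1}).$$
The recursive algorithm is described in Figure~\ref{f:arrange}.

\begin{figure}[th]
\begin{framed}
\noindent\textsc{Arrange}$(i)$, on a cube of dimension $n_i$
\begin{enumerate}
\item If $i=I$, sort the packets by name using Sharesort, and stop.
\item Run the protocol of Lemma~\ref{l:hash} with the router $R_i$ and $D$ parts.
\item Move the failed packets to the second half of the cube, and sort them there by name using sparse sorting.
\item Run \textsc{Arrange}$(i+1)$ on the delivered copies, in all bundles of all parts in parallel.
\end{enumerate}
\end{framed}
\caption{Placing a sparse set of packets so that it respects a fixed layout. All calls at the same depth use the same tables.}\label{f:arrange}
\end{figure}

\begin{lemma}\label{l:arrange}
For every $i\le I$ there is a layout for $Q_{n_i}$, with at most $(2D)^{I-i}$ labels, for which the following holds. Suppose that \textsc{Arrange}$(i)$ gets at most $2^{n_i-\kappa_i}$ packets at distinct nodes, at most $2^{i\sqrt d}$ of which share any one name. Then it produces a placement that respects the layout and contains a copy of every packet. Moreover, \textsc{Arrange}$(0)$ takes $O(d)$ steps.
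\end{lemma}
\begin{proof}
We use downward induction on $i$. For $i=I$ a single label with the usual order suffices.

Let $i<I$. Lemma~\ref{l:hash} applies with $n=n_i$ and $\kappa=\kappa_i$, because
$$D\big(\kappa_i-(\kappa_{i+1}+\sqrt d+1)-\log(4D)\big)\ge D\Delta/2\ge6d.$$
The number of failed packets is at most
$$2^{\,i\sqrt d+n_i-n_{i+1}}\le2^{(1-\xi_0/2)(n_i-1)},$$
where we used $i\sqrt d=o(n_i)$. So Step 3 takes $O(n_i)$ steps. By the definition of $R_i$, every bundle has at most $2^{n_{i+1}-\kappa_{i+1}}$ delivered copies. They are at distinct nodes, and at most $2^{(i+1)\sqrt d}$ of them share a name. So the induction hypothesis applies in Step 4.

We now define the layout. The second half of the cube gets one label, with the usual order. A node of part $q$, whose position within its bundle has label $\beta$ in the layout for $i+1$, gets the label $(q,\beta)$. This label compares names first by the hash function $g_q$, and breaks ties by the order of $\beta$. Every copy placed in bundle $u$ of part $q$ has a name $t$ with $g_q(t)=u$, so the placement respects the layout. Every packet either fails or has a delivered copy, so it appears in the placement. The number of labels is at most $D(2D)^{I-i-1}+1\le(2D)^{I-i}$.

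Steps 2 and 3 at depth $i$ take $O(n_i+d(n_{i+1}/d)^{1/3})$ steps. Since $n_i\le\xi_0^id$, these terms sum to $O(d)$. Step 1 at depth $I$ takes $O(n_I\log^2n_I)=O(d)$ steps.
\end{proof}

We can now prove Theorem~\ref{t:main}, which we state again.

\begin{theorem}
There is a deterministic algorithm, in the model of Section~\ref{ss:model}, that given packets with distinct sources and distinct destinations on the $N$-node hypercube, delivers all of them in $O(\log N)$ steps.
\end{theorem}
\begin{proof}
After Lemmas~\ref{l:phase1} and~\ref{l:phase2}, at most $2^{d-\kappa_0}$ packets remain. They have distinct names and are at distinct nodes. By Lemma~\ref{l:arrange}, \textsc{Arrange}$(0)$ places copies of all of them so as to respect a fixed layout with at most
$$(2D)^I=2^{O(\log^2\lambda)}\le d$$
labels. Lemma~\ref{l:layout} delivers them. Each of these four protocols takes $O(d)$ steps.
\end{proof}

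\begin{rem}
The contents of the packets need not be duplicated. Run the algorithm on the names alone. Let every destination flag one of the copies that reached it, and acknowledge as in Lemma~\ref{l:ack}. Then send each real packet along the path and the schedule of its flagged copy. This triples the number of steps.
\end{rem}

\section{Open Problems}

\begin{itemize}
\item Can a permutation be routed deterministically in $O(\log N)$ steps when a node may use only one edge per step, or on bounded degree relatives of the hypercube such as the shuffle-exchange graph? Section~\ref{s:dense} and Lemma~\ref{l:layout} depend heavily on using many edges at once.

\item Can the tables be made explicit, with $\mathrm{poly}\log N$ bits per node? The large tables are those that hash the names and rank them.

\item Can one sort deterministically in $O(\log N)$ steps in our model? We may hash the names because the inverse map is a fixed permutation of the nodes. No such map is available for arbitrary keys.

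\item The hypercube has enough edges to carry $\log N$ permutations in $O(\log N)$ steps. Can this be done on-line without randomness?
\end{itemize}

\end{document}
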